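\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Hit}{\mathrm{Hit}}
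\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Flatness of the Hitchin map for real groups]{The nilpotent cone and the flatness of the Hitchin map for real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the dimension of the nilpotent cone in the moduli stack of semistable Higgs bundles for an arbitrary connected real form of a semisimple group. On a curve of genus $g$, it is $g-1$ times an integer which can be read off from $\fsl_2$-triples. We use this to determine all the real forms whose Hitchin map is flat. Apart from the compact and complex groups, the simple ones are $\SU^*(2n)$, $\mathrm{Sp}(p,q)$, $\mathrm{SO}(n,1)$ with $n\geq 3$, $\SU(p,q)$ with $p\geq 5q-2$, $E_{6(-26)}$ and $F_{4(-20)}$.
\end{abstract}
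\maketitle

\tableofcontents

\section{Introduction}

For a complex semisimple group, the Hitchin map \cite{Hitchin} is flat, so that even its most singular fibres have the dimension of a general one. This follows from the computation of the dimension of the fibre over zero, the \emph{global nilpotent cone}, due to Laumon \cite{Laumon} in type A and to Faltings \cite{Faltings}, Beilinson \& Drinfeld \cite{BD} and Ginzburg \cite{Ginzburg} in general. It underlies the quantisation of the Hitchin system in \cite{BD}. An analogue for twists of higher degree is a key step in the support theorem of Chaudouard \& Laumon \cite{CL}.

A real form $G_\R$ has its own Higgs bundles, which correspond to surface group representations in $G_\R$ \cite{GGM}, and its own Hitchin map \cite{GPR}. The general fibres of this map have been described by spectral data in many examples, e.g. \cite{Schaposnik}, \cite{HS}, and its regular locus has been described by gerbes and cameral data \cite{GP}, \cite{HM}. There are local dimension formulae for some symmetric spaces of type A \cite{Polak}, \cite{HL}; these concern Higgs fields which are generically regular semisimple. The nilpotent cone is known to be a deformation retract of the moduli space \cite{FGN}, but to our knowledge its dimension has not been determined in general, and it has not been known for which real forms the Hitchin map is flat. In the complex case the nilpotent cone is Lagrangian, and this fixes its dimension. There is no such constraint for a real form.

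In this paper we answer both questions. We work throughout with the stack $\mM^{ss}$ of semistable $G_\R$-Higgs bundles on a curve $\Sigma$ of genus $g\geq 2$, and write $\mN^{ss}$ for its nilpotent cone. We begin with the unitary groups, where the answer is least expected.

\subsection{The Hitchin map for $\SU(p,q)$}

Let $p\geq q\geq 1$. An $\SU(p,q)$-Higgs bundle consists of vector bundles $V_+$ and $V_-$ of ranks $p$ and $q$, with $\det(V_+\oplus V_-)$ trivial, and maps $\beta:V_-\to V_+\otimes K$ and $\gamma:V_+\to V_-\otimes K$. The Hitchin map records the characteristic polynomial of $\gamma\beta$.

\begin{example}
Let $q=1$. The expected dimension of a Hitchin fibre is $(p^2+2p-3)(g-1)$. If $V_+$ is semistable of degree zero and $\beta=0$, then every choice of $\gamma$ gives a point of $\mN^{ss}$, and these points form a family of dimension at least $(p^2+p)(g-1)$. This is too large when $p\leq 2$.
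\end{example}

In higher rank, larger families come from Higgs bundles which contain copies of the uniformising Higgs bundle of $\Sigma$. They lead to the following threshold.

\begin{theorem}[Theorem \ref{Criterionthm}, Proposition \ref{SUprp}]
The Hitchin map on the stack of semistable $\SU(p,q)$-Higgs bundles is flat if and only if $p\geq 5q-2$.
\end{theorem}

\subsection{General real forms}

Let $\fg=\fh\oplus\fm$ be the complexified Cartan decomposition of $\fg_\R$. Consider an $\fsl_2$-triple $(e,h,f)$, possibly zero, with $e,f\in\fm$ and $h\in\fh$, together with a rational cocharacter $\mu$ in $\fh$ which commutes with $h$ and satisfies $[\mu,e]=e$. Superscripts will denote eigenvalues of $\mu$. We set
\[
c(\fg_\R)=\min\Big\{\tr\big(1+\ad\, h\,|\,\fh^{\mu<0}\big)+\tr\big(1-\ad\, h\,|\,\fm^{\mu<1}\big)\Big\},
\]
where the minimum runs over all such data.

\begin{theorem}[Theorem \ref{Dimensionthm}]\label{IntroDimthm}
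The nilpotent cone $\mN^{ss}$ has dimension $(g-1)(\dim\fg-c(\fg_\R))$.
\end{theorem}

For instance, the nilpotent cone for $\mathrm{SL}_n(\R)$ has dimension $\lfloor n^2/2\rfloor(g-1)$ (Example \ref{SLnexm}), although the general Hitchin fibre is finite.

\begin{theorem}[Theorem \ref{Classificationthm}]\label{IntroFlatthm}
The Hitchin map on $\mM^{ss}$ is flat if and only if every simple ideal of $\fg_\R$ is compact, complex, or isomorphic to one of
\[
\fsu^*(2n),\quad \fsp(p,q),\quad \fso(n,1)\ (n\geq 3),\quad \fsu(p,q)\ (p\geq 5q-2),\quad \mathfrak{e}_{6(-26)},\quad \mathfrak{f}_{4(-20)}.
\]
In these cases $\mM^{ss}$ is a local complete intersection of pure dimension $(g-1)\dim\fg$.
\end{theorem}

To prove Theorem \ref{IntroDimthm}, we give each point of $\mN^{ss}$ an optimal filtration in the manner of Kempf \cite{Kempf}. The filtered object has unobstructed deformations, so the dimension of its stratum is an affine function of the degrees of its graded pieces. We bound these degrees by the degrees of a Higgs bundle built from an $\fsl_2$-triple. The vanishing of obstructions is modelled on the behaviour of holomorphic chains under a perturbation of the stability parameter \cite{GHS}, \cite{BGGH}. The bound is a version for arbitrary characters of the Arakelov--Milnor inequality of Biquard, Collier, Garc\'ia-Prada \& Toledo \cite{BCGT}, which also uses relative invariants of prehomogeneous spaces.

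\subsection{Structure of the paper}

Section \ref{Backgroundscn} collects the facts we need about real Higgs bundles. In Section \ref{Triplesscn} we study the invariant $c(\fg_\R)$, and in Section \ref{Conescn} we prove Theorem \ref{IntroDimthm}. Theorem \ref{IntroFlatthm} is proved in Section \ref{Flatscn}, using calculations for $\fsu(p,q)$ and $\fsp(p,q)$ which are given in Appendix \ref{Classicalscn}.

\subsection{Notational conventions}

$G$ is a connected complex semisimple group with an involution $\theta$, $H$ is the identity component of $G^\theta$, and $G_\R$ is the corresponding connected real form. We fix a maximal torus $T\leq H$ and write $\ft_\Q\subset\ft$ for its space of rational cocharacters. The Killing form of $\fg$ is denoted $\langle\cdot,\cdot\rangle$; it is positive definite on $\ft_\Q$. For $\mu\in\ft_\Q$, we write $P_\mu$ and $L_\mu$ for the connected subgroups of $H$ with Lie algebras $\fh^{\mu\geq0}$ and $\fh^{\mu=0}$.

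$\Sigma$ is a smooth connected complex projective curve of genus $g\geq2$, with canonical bundle $K$ and function field $F$. Dimensions are always those of stacks.

\section{Higgs bundles for real forms}\label{Backgroundscn}

This section fixes our terminology and recalls standard results.

\subsection{The isotropy representation}

Let $\fa\subseteq\fm$ be a Cartan subspace, of dimension $r$, with little Weyl group $W$. We use the following results of Kostant \& Rallis \cite{KR}. The ring $\C[\fm]^H=\C[\fa]^W$ is a polynomial ring on homogeneous generators of degrees $d_1,\dots,d_r\geq2$; let $\chi:\fm\to\fa/W$ be the quotient map. The fibre $\chi^{-1}(0)$ has pure codimension $r$ and consists of finitely many $H$-orbits. The orbits of codimension $r$ in $\fm$ are called \emph{regular}, and $\chi$ is smooth along them. We put
\[
b(\fg_\R)=\sum_{i=1}^r(2d_i-1)=r+2N,
\]
where $N$ is the number of reflections in $W$.

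Every nilpotent $e\in\fm$ belongs to a \emph{normal} $\fsl_2$-triple $(e,h,f)$, i.e. one with $h\in\fh$ and $f\in\fm$. If $e$ is an eigenvector for some elements of $\ft_\Q$, the triple can be chosen so that $h$ commutes with them and $f$ has the opposite eigenvalues \cite{Vinberg}. These statements are linear algebra, and remain true over $F$. The slice $e+\fm^f$, where $\fm^f=\ker(\ad f|_\fm)$, is transverse to the $H$-orbits. It is contracted to $e$ by a $\C^*$-action under which a coordinate of $h$-weight $-2j$ has weight $j+1$, and the $i$-th invariant has weight $d_i$. If $e$ is regular, $\chi$ maps the slice isomorphically onto $\fa/W$.

\subsection{Filtrations and semistability}

A \emph{$G_\R$-Higgs bundle} is a pair $(E,\Phi)$, where $E$ is an $H$-bundle on $\Sigma$ and $\Phi\in H^0(E(\fm)\otimes K)$.

\begin{definition}
A \emph{filtration} of $E$ is an element $\mu\in\ft_\Q$ together with a reduction $E_P$ of $E$ to $P=P_\mu$. If $\xi\in\ft_\Q$ is central in $L_\mu$, we write $\deg(\xi)\in\Q$ for the degree of $E_P$ on the rational character $\langle\xi,\cdot\rangle$. The Higgs bundle $(E,\Phi)$ is \emph{semistable} if $\deg(\mu)\leq0$ for every filtration such that $\Phi$ takes values in $E_P(\fm^{\mu\geq0})\otimes K$.
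\end{definition}

\begin{remark}\label{Filtrationrmk}
This is the usual notion of semistability \cite{GGM}. We use the same terminology for filtrations of $L_\mu$-bundles. We have
\begin{equation}\label{Degreeeqn}
\deg(\mu)=\sum_{w}w\cdot\deg E_P(\fg^{\mu\geq w}/\fg^{\mu>w}).
\end{equation}
Summation by parts shows that $(E,\Phi)$ is semistable whenever the Higgs vector bundle $(E(\fg),\ad\,\Phi)$ is.

Bundles for connected reductive groups are trivial over $F$, and reductions to parabolic subgroups extend from the generic point to $\Sigma$. Thus a rational cocharacter of the generic automorphism group of $E$ determines a filtration. Whether $\Phi$ takes values in an associated subbundle can be checked at the generic point.
\end{remark}

The map $\chi$ induces the \emph{Hitchin map}
\[
\Hit:\mM^{ss}\longrightarrow\mA=\bigoplus_{i=1}^rH^0(K^{d_i}),\qquad \dim\mA=(g-1)\,b(\fg_\R),
\]
and $\mN^{ss}=\Hit^{-1}(0)$. Semistability is an open condition. For each topological type of $E$, the semistable Higgs bundles have a moduli space, constructed as a good quotient, which is projective over $\mA$ \cite[Section 2.8.1]{Schmitt}. In particular, $\Hit$ is a closed map on each topological type.

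\section{Weighted triples}\label{Triplesscn}

We rewrite the invariant $c(\fg_\R)$ as a sum of non-negative terms, and calculate it in a first example.

\begin{definition}
A \emph{weighted triple} $\bt=(e,h,f;\mu)$ is a normal triple, possibly zero, with $h\in\ft$, together with $\mu\in\ft_\Q$ such that $[\mu,e]=e$ and $[\mu,f]=-f$. We set
\[
c(\bt)=\tr\big(1+\ad\,h\,|\,\fh^{\mu<0}\big)+\tr\big(1-\ad\,h\,|\,\fm^{\mu<1}\big),
\]
and $c(\fg_\R)$ is the minimum of $c(\bt)$ over all weighted triples.
\end{definition}

Since $h$ has trace zero on both $\fh$ and $\fm$, we have
\begin{equation}\label{Complementeqn}
\dim\fg-c(\bt)=\tr\big(1+\ad\,h\,|\,\fh^{\mu\geq0}\big)+\tr\big(1-\ad\,h\,|\,\fm^{\mu\geq1}\big).
\end{equation}

The element $\nu=\mu-h/2$ centralises the triple. So $\fg$ is a direct sum of $\theta$-stable irreducible $\fsl_2$-modules on which $\nu$ acts by scalars, which we call \emph{strings}. A string has a \emph{length} $l=2j+1$, its dimension, and a \emph{centre} $u$, the eigenvalue of $\nu$. Its weight vectors lie alternately in $\fh$ and $\fm$. We call the highest and lowest of them its \emph{top} and \emph{bottom}; their $\mu$-weights are $u+j$ and $u-j$.

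\begin{lemma}\label{Stringlem}
We have
\begin{equation}\label{Stringeqn}
c(\bt)=\sum_{\text{top in }\fh,\ u<-j}l\ +\sum_{\text{bottom in }\fm,\ u<j+1}l,
\end{equation}
where the sums run over the strings in $\fg$.
\end{lemma}

\begin{proof}
Let $v\in\fh$ be a vector of $h$-weight $k$ in a string, other than its top. Then $v\in\fh^{\mu<0}$ if and only if $[e,v]\in\fm^{\mu<1}$, and in this case the two vectors contribute $(1+k)+(1-k-2)=0$ to $c(\bt)$. The vectors which are not paired off in this way are the tops in $\fh$ and the bottoms in $\fm$.
\end{proof}

We refer to the part of (\ref{Stringeqn}) coming from a submodule as its \emph{contribution}.

\begin{lemma}\label{Regularlem}
If $e$ is regular then $c(\bt)\geq b(\fg_\R)$, with equality when $\mu=h/2$. In particular $c(\fg_\R)\leq b(\fg_\R)$.
\end{lemma}

\begin{proof}
The bottoms in $\fm$ form a basis of $\fm^f$. The isomorphism $e+\fm^f\cong\fa/W$ shows that their strings have lengths $2d_i-1$, and that $\nu$ acts trivially on them. So they contribute $b(\fg_\R)$. If $\nu=0$, the first sum in (\ref{Stringeqn}) is empty.
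\end{proof}

\begin{lemma}\label{Doublelem}
Let $U$ be a submodule for the triple and $\nu$, such that $U\cap\theta U=0$ and $U\oplus\theta U$ is self-dual. Then $U\oplus\theta U$ contributes at least $\dim U$.
\end{lemma}

\begin{proof}
Each irreducible summand of $U$ gives one top in $\fh$ and one bottom in $\fm$, with the same $l$ and $u$. By self-duality, the collection of pairs $(l,u)$ is symmetric under $u\mapsto-u$. So the contribution is $\sum_{u>j}l+\sum_{u<j+1}l\geq\dim U$, where the sums run over the summands of $U$.
\end{proof}

\begin{example}\label{SLnexm}
Let $\fg_\R=\fsl_n(\R)$, so that $\fm$ consists of the traceless self-adjoint operators on an orthogonal space $V$. Decompose $V$ into irreducible modules $V_a$ for the triple and $\nu$, with $V_a$ dual to $V_{a^*}$ under the form.

The involution permutes the blocks $\Hom(V_b,V_a)$ with $b\neq a^*$ freely, so these contribute at least half of their dimension by Lemma \ref{Doublelem}. An element of $\Hom(V_{a^*},V_a)$ commuting with $e$ is self-adjoint, since $V_{a^*}$ is cyclic. So the strings in the remaining blocks have odd length and both ends in $\fm$. Those with $u\leq0$ contribute, and they make up at least half of the dimension.

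The scalars contribute $1$, so $c(\bt)\geq\lceil n^2/2\rceil-1$. Equality holds for $e=0$ and $\mu$ regular and large. Hence $\dim\fg-c(\fg_\R)=\lfloor n^2/2\rfloor$.
\end{example}

\section{The dimension of the nilpotent cone}\label{Conescn}

We now prove Theorem \ref{IntroDimthm} by covering $\mN^{ss}$ with stacks of filtered Higgs bundles.

\subsection{Filtered Higgs bundles}

For $\mu\in\ft_\Q$, let $\mF_\mu$ be the stack of pairs $(E_P,\Phi)$, where $E_P$ is a $P_\mu$-bundle and $\Phi\in H^0(E_P(\fm^{\mu\geq1})\otimes K)$. It maps representably to the stack of nilpotent $G_\R$-Higgs bundles. Its deformation complex is
\[
C^\bullet:\ E_P(\fh^{\mu\geq0})\xrightarrow{\ \ad\,\Phi\ }E_P(\fm^{\mu\geq1})\otimes K.
\]
Let $s_\mu\in\ft_\Q$ be the central element of $\fh^{\mu=0}$ defined by
\[
\langle s_\mu,x\rangle=\tr(\ad\,x\,|\,\fm^{\mu\geq1})-\tr(\ad\,x\,|\,\fh^{\mu\geq0}).
\]
It takes only finitely many values as $\mu$ varies. By Riemann--Roch, $-\chi(C^\bullet)$ is the integer
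\begin{equation}\label{Virtualeqn}
v(E_P)=(g-1)\big(\dim\fh^{\mu\geq0}+\dim\fm^{\mu\geq1}\big)+\deg(s_\mu).
\end{equation}
For a weighted triple $\bt=(e,h,f;\mu)$, (\ref{Complementeqn}) reads
\begin{equation}\label{Complement2eqn}
\dim\fg-c(\bt)=\dim\fh^{\mu\geq0}+\dim\fm^{\mu\geq1}-\langle s_\mu,h\rangle.
\end{equation}

\begin{remark}\label{Dimensionrmk}
Locally on the smooth stack of $P_\mu$-bundles, the cohomology of $E_P(\fm^{\mu\geq1})\otimes K$ is computed by a map of vector bundles $\mathcal V^0\to\mathcal V^1$. So $\mF_\mu$ is cut out of the total space of $\mathcal V^0$ by $\mathrm{rk}\,\mathcal V^1$ equations, and it has dimension at least $v(E_P)$ at $(E_P,\Phi)$. If $\mathbb H^2(C^\bullet)=0$, it is smooth of dimension $v(E_P)$ at this point.

In the same way, $\mM^{ss}$ has dimension at least $(g-1)\dim\fg$ at every point, and it is a local complete intersection wherever equality holds.
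\end{remark}

\begin{proposition}\label{Lowerprp}
For every weighted triple $\bt$, $\dim\mN^{ss}\geq(g-1)(\dim\fg-c(\bt))$.
\end{proposition}

\begin{proof}
Choose a square root of $K$, a non-torsion line bundle $M$ of degree zero, and an integer $n>0$ such that $n\nu$ is a cocharacter of $T$. The cocharacters $h$ and $n\nu$ turn $K^{-1/2}$ and $M$ into a $T$-bundle $E_T$, for which a vector of $h$-weight $k$ and $\nu$-weight $u$ spans the line bundle $K^{-k/2}\otimes M^{nu}$.

The element $e$ defines a Higgs field, and so a point $x$ of $\mF_\mu$. The adjoint Higgs bundle is a direct sum of symmetric powers of the uniformising Higgs bundle $K^{1/2}\oplus K^{-1/2}$, twisted by powers of $M$. Hence it is semistable. We have $\deg(s_\mu)=-(g-1)\langle s_\mu,h\rangle$, so by (\ref{Virtualeqn}), (\ref{Complement2eqn}) and Remark \ref{Dimensionrmk}, $\mF_\mu$ has dimension at least $(g-1)(\dim\fg-c(\bt))$ at $x$.

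It remains to see that the map from $\mF_\mu$ to the stack of Higgs bundles is unramified at $x$. The tangent space to its fibre consists of the sections $z$ of $E_T(\fh^{\mu<0})$ with $[z,e]=0$. Such a section is a sum of sections of line bundles $K^{-k/2}\otimes M^{nu}$ with $k\geq0$ and $k/2+u<0$. In particular $u\neq0$, and these line bundles have no sections.
\end{proof}

\subsection{Optimal filtrations}

Fix a point $(E,\Phi)$ of $\mN^{ss}$. We call a filtration $(\mu,E_P)$ \emph{admissible} if $(E_P,\Phi)$ is a point of $\mF_\mu$. An admissible filtration exists, since we may take $\mu=h/2$ for a normal triple through $\Phi$ over $F$. Every admissible filtration has $\deg(\mu)\leq0$, by semistability.

For an admissible filtration we write $L=L_\mu$ and $U=\fm^{\mu=1}$. We let $E_L$ be the associated $L$-bundle, and let $\Phi_1\in H^0(E_L(U)\otimes K)$ be the image of $\Phi$.

\begin{lemma}\label{Optimallem}
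For every $\varepsilon>0$ there is an admissible filtration and an integer $n>0$ with $|\mu|<\varepsilon n$, such that
\begin{equation}\label{Optimaleqn}
n\deg(\sigma)\leq\langle\mu,\sigma\rangle
\end{equation}
for every filtration $(\sigma,E_Q)$ of $E_L$ for which $\Phi_1$ takes values in $E_Q(U^{\sigma\geq0})\otimes K$.
\end{lemma}

\begin{proof}
For $n>0$, consider the function $\Psi=n\deg(\mu)-|\mu|^2/2$ on admissible filtrations. It is bounded above by $0$, and we first show that it attains its supremum.

Fix a Borel subgroup $B\geq T$ of $H$. Up to conjugation, every filtration comes from a reduction $E_B$ and a dominant $\mu$. For fixed $E_B$, $\deg$ is a linear function of $\mu$ which is integral on cocharacters. The admissible dominant $\mu$ form a polyhedron, cut out by the dominance conditions and by the inequalities $\omega(\mu)\geq1$, where $\omega$ runs over the weights of the smallest $B$-submodule of $\fm$ in which $\Phi$ takes its values. Only finitely many polyhedra arise. The maximum of $\Psi$ on one of them is its critical value on the affine span of a face. This is attained at a rational point, and it is a rational number whose denominator is bounded independently of $E_B$. So the supremum is attained.

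Let $(\mu,E_P)$ be a maximiser, and let $\mu_0$ be a fixed admissible filtration. Since $\deg(\mu)\leq0$, we have $|\mu|^2\leq|\mu_0|^2-2n\deg(\mu_0)$. Hence $|\mu|<\varepsilon n$ for large $n$.

Finally, let $(\sigma,E_Q)$ be as in the statement. For small rational $t>0$, the preimage of $Q$ in $P_\mu$ is $P_{\mu+t\sigma}$, and $\fm^{\mu+t\sigma\geq1}=\fm^{\mu>1}\oplus U^{\sigma\geq0}$. So $E_Q$ defines an admissible filtration of type $\mu+t\sigma$ and of degree $\deg(\mu)+t\deg(\sigma)$. The derivative of $\Psi$ at $t=0$ is non-positive, which is (\ref{Optimaleqn}).
\end{proof}

In the next two lemmas, the filtration is the one given by Lemma \ref{Optimallem}.

\begin{lemma}\label{Vanishinglem}
We have $\mathbb H^2(C^\bullet)=0$.
\end{lemma}

\begin{proof}
By Serre duality, $\mathbb H^2(C^\bullet)$ is dual to the kernel of
\[
\ad\,\Phi:H^0\big(E_P(\fm/\fm^{\mu>-1})\big)\longrightarrow H^0\big(E_P(\fh/\fh^{\mu>0})\otimes K\big).
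\]
The leading term of a non-zero element of this kernel is a non-zero section $z$ of $E_L(\fm^{\mu=w})$, for some $w\leq-1$, with $[z,\Phi_1]=0$.

Over $F$, complete $z$ to a normal triple $(z,\sigma,z')$ with $\sigma$ commuting with $\mu$. Then $\sigma$ is a cocharacter of $L$ over $F$, and it defines a filtration $(\sigma,E_Q)$ of $E_L$. Since $\Phi_1$ centralises $z$, it takes values in $U^{\sigma\geq0}$, so (\ref{Optimaleqn}) applies.

For $k>0$, $(\ad\,z)^k$ is a generic isomorphism from the graded piece of $E_Q(\fg)$ of $\sigma$-weight $-k$ to that of weight $k$. So $\deg(\sigma)\geq0$ by (\ref{Degreeeqn}). On the other hand,
\[
\langle\mu,\sigma\rangle=\langle\mu,[z,z']\rangle=w\langle z,z'\rangle=\tfrac{w}{2}|\sigma|^2<0.
\]
This contradicts (\ref{Optimaleqn}).
\end{proof}

\begin{lemma}\label{Degreelem}
For every $s\in\ft_\Q$ central in $L$, there is a weighted triple $(e,h,f;\mu)$ such that
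\[
\deg(s)\leq-(g-1)\langle s,h\rangle+\varepsilon|s|.
\]
\end{lemma}

\begin{proof}
Trivialise $E_L$ and $K$ over $F$, and let $x\in U\otimes F$ be the value of $\Phi_1$. Among the rational cocharacters $\sigma$ of $L$ over $\overline F$ for which $x$ lies in $U^{\sigma\geq0}$, choose one maximising $2\langle s,\sigma\rangle-|\sigma|^2$. If $\langle s,\sigma\rangle\leq0$ for all of them, we take $\sigma=0$. Otherwise the problem is to maximise $\langle s,\sigma\rangle/|\sigma|$ and then to rescale. This is Kempf's problem for the point $(x,1)$ of $U\times\mathbb A^1$ and the subvariety $U\times\{0\}$, where $L$ acts on $\mathbb A^1$ by a positive multiple of $\langle s,\cdot\rangle$. By \cite[Theorems 3.4 and 4.2]{Kempf}, a maximiser exists and can be chosen over $F$. We have $|\sigma|\leq|s|$.

After changing the trivialisation, we may assume that $\sigma\in\ft_\Q$. It defines a filtration of $E_L$, and (\ref{Optimaleqn}) gives
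\begin{equation}\label{Sigmaeqn}
\deg(\sigma)\leq\varepsilon|s|.
\end{equation}

Let $Z$ be the centraliser of $\sigma$ in $L$, let $x_0$ be the component of $x$ in $U^{\sigma=0}$, and put $\tau=\sigma-s$, which is central in $Z$. Suppose that $\sigma'$ is a cocharacter of $Z$ over $\overline F$ such that $x_0$ has no components of negative $\sigma'$-weight. Then $x$ lies in $U^{\sigma+t\sigma'\geq0}$ for small $t>0$, so $\langle\tau,\sigma'\rangle\geq0$ by maximality. By the Hilbert--Mumford criterion for characters \cite[Proposition 2.5]{King}, there is a polynomial $\Delta$ on $U^{\sigma=0}$ with $\Delta(x_0)\neq0$, which is semi-invariant for $Z$ with character $m\langle\tau,\cdot\rangle$ for some $m>0$. We may take $\Delta$ to have complex coefficients.

Since $\mu$ acts on $U$ with weight $1$, $\Delta$ is homogeneous of degree $m\langle\tau,\mu\rangle$. Evaluating it on the $\sigma$-graded part of $\Phi_1$ gives a non-zero section of a line bundle on $\Sigma$, so
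\begin{equation}\label{Taueqn}
\deg(\tau)+(2g-2)\langle\tau,\mu\rangle\geq0.
\end{equation}

Now choose a complex point $e\in U^{\sigma=0}$ with $\Delta(e)\neq0$, and complete it to a normal triple with $h\in\mathrm{Lie}(Z)$ and $[\mu,f]=-f$. Conjugating by $Z$, we may assume that $h\in\ft$. The element $\mu-h/2$ of $\mathrm{Lie}(Z)$ annihilates $e$, and $\Delta(e)\neq0$, so $\langle\tau,\mu\rangle=\langle\tau,h\rangle/2$. Moreover $\langle\sigma,h\rangle=\langle[\sigma,e],f\rangle=0$. Therefore, by (\ref{Sigmaeqn}) and (\ref{Taueqn}),
\[
\deg(s)=\deg(\sigma)-\deg(\tau)\leq\varepsilon|s|+(g-1)\langle\tau,h\rangle=\varepsilon|s|-(g-1)\langle s,h\rangle.\qedhere
\]
\end{proof}

\begin{theorem}\label{Dimensionthm}
The stack $\mN^{ss}$ has dimension $(g-1)(\dim\fg-c(\fg_\R))$.
\end{theorem}

\begin{proof}
The lower bound is Proposition \ref{Lowerprp}. For the upper bound, choose $\varepsilon$ such that $\varepsilon|s_\mu|<1$ for all $\mu$, and give a point of $\mN^{ss}$ the filtration of Lemma \ref{Optimallem}. By Lemma \ref{Degreelem} for $s=s_\mu$, together with (\ref{Virtualeqn}) and (\ref{Complement2eqn}), there is a weighted triple $\bt$ with
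\[
v(E_P)<(g-1)(\dim\fg-c(\bt))+1.
\]
Both sides are integers, so $v(E_P)\leq(g-1)(\dim\fg-c(\fg_\R))$. By Lemma \ref{Vanishinglem}, $\mF_\mu$ is smooth of dimension $v(E_P)$ at the corresponding point.

Thus $\mN^{ss}$ is covered by the images of countably many representable maps from stacks of finite type, each of dimension at most $(g-1)(\dim\fg-c(\fg_\R))$. Since $\C$ is uncountable, the upper bound follows.
\end{proof}

\section{Flatness of the Hitchin map}\label{Flatscn}

We reduce the flatness of $\Hit$ to the equality $c(\fg_\R)=b(\fg_\R)$, and then decide when this holds.

\subsection{A numerical criterion}

\begin{lemma}\label{Genericlem}
Over a dense open subset of $\mA$, the stack $\mM^{ss}$ is smooth of dimension $(g-1)\dim\fg$.
\end{lemma}

\begin{proof}
The obstruction space at $(E,\Phi)$ is dual to the space of $z\in H^0(E(\fm))$ with $[z,\Phi]=0$. Over a dense open subset of $\mA$, $\Phi$ is generically regular semisimple. Suppose that this holds and that there is such a $z\neq0$.

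Generically, $z$ lies in the Cartan subspace containing $\Phi$. Its invariants are constant on $\Sigma$, so it is generically conjugate to some $z_0\in\fa\setminus\{0\}$. Let $W'$ be the stabiliser of $z_0$ in $W$, a proper parabolic subgroup. The pair $(\Phi,z)$ lifts $\Hit(E,\Phi)$ to a rational section of $(\fa\otimes K)/W'$, and this section is regular since $\fa/W'\to\fa/W$ is finite.

If $W'$ contains $N'$ reflections, the space of such sections has dimension $(g-1)(r+2N')+\dim\fa^{W'}$. This is less than $\dim\mA$, because $N-N'\geq\dim\fa^{W'}\geq1$. So $\Hit(E,\Phi)$ lies in one of finitely many proper subvarieties of $\mA$.
\end{proof}

\begin{theorem}\label{Criterionthm}
No fibre of $\Hit$ has dimension greater than that of $\mN^{ss}$. The map $\Hit$ is flat if and only if $c(\fg_\R)=b(\fg_\R)$, and in this case $\mM^{ss}$ is a local complete intersection of pure dimension $(g-1)\dim\fg$.
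\end{theorem}

\begin{proof}
Fix a topological type. The locus where the local fibre dimension of $\Hit$ exceeds a given number is closed and stable under scaling the Higgs field. Its image in $\mA$ has the same properties, so it contains $0$ if it is non-empty. This proves the first statement.

If $c(\fg_\R)=b(\fg_\R)$, then by Theorem \ref{Dimensionthm} every fibre has dimension at most $(g-1)\dim\fg-\dim\mA$. By Remark \ref{Dimensionrmk}, $\mM^{ss}$ is then a local complete intersection of pure dimension $(g-1)\dim\fg$. In particular it is Cohen--Macaulay, and since $\mA$ is smooth, $\Hit$ is flat.

Conversely, if $\Hit$ is flat, every irreducible component of $\mM^{ss}$ dominates $\mA$, and so has dimension $(g-1)\dim\fg$ by Lemma \ref{Genericlem}. Hence $\dim\mN^{ss}=(g-1)(\dim\fg-b(\fg_\R))$, and Theorem \ref{Dimensionthm} gives $c(\fg_\R)=b(\fg_\R)$.
\end{proof}

\begin{remark}
When $\Hit$ is flat, so is the Hitchin map on the coarse moduli space, since taking invariants under a reductive group preserves flatness. We do not address the converse for the coarse space, which collapses families of strictly semistable Higgs bundles.
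\end{remark}

\subsection{The classification}

Most real forms are excluded by the following observation.

\begin{proposition}\label{Multiplicityprp}
If $\fg_\R$ has a restricted root $\alpha$ of multiplicity one such that neither $2\alpha$ nor $\alpha/2$ is a root, then $c(\fg_\R)<b(\fg_\R)$.
\end{proposition}

\begin{proof}
Let $x$ be a general point of $\ker\alpha\subset\fa$. Its centraliser in $\fm$ has dimension $r+1$, so $H\cdot x$ has codimension $r+1$. The gradient at $x$ of any invariant lies in $\fa$ and is fixed by the reflection in $\alpha$. So $H\cdot x$ lies in the critical locus of $\chi$.

The critical locus is a closed cone. By semicontinuity of fibre dimension, its intersection with $\chi^{-1}(0)$ has codimension at most $r+1$ in $\fm$. It contains no regular element, so it contains a nilpotent orbit $H\cdot e$ of codimension exactly $r+1$.

The slice $S=e+\fm^f$ has coordinates of weights $w_1,\dots,w_{r+1}$. It meets $\chi^{-1}(0)$ in a curve $Y$, every component of which contains $e$, and whose other points are regular. Consider the derivation
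\[
\xi(\varphi)=\frac{d\varphi\wedge d\chi_1\wedge\dots\wedge d\chi_r}{d\mathrm{vol}_S}
\]
of $\C[S]$. It is homogeneous of degree $\sum d_i-\sum w_k$, it is tangent to $Y$, and $e$ is its only zero on $Y$.

If its degree were negative, $\xi$ would integrate to an action of the additive group. Orbits of this group on an affine variety are closed, so the orbit of a point of $Y\setminus\{e\}$ would be a component of $Y$, and would contain the fixed point $e$. This is absurd, so $\sum w_k\leq\sum d_i$. Taking $\mu=h/2$ in Lemma \ref{Stringlem}, we obtain
\[
c(\bt)=\sum_{k=1}^{r+1}(2w_k-1)\leq 2\sum_{i=1}^rd_i-r-1=b(\fg_\R)-1.\qedhere
\]
\end{proof}

The non-compact simple real Lie algebras to which Proposition \ref{Multiplicityprp} does not apply are listed in Table \ref{Formstbl} (see \cite[Chapter X, Table VI]{Helgason}).

\begin{table}[ht]
\centering
\caption{The remaining simple real Lie algebras}\label{Formstbl}
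\begin{tabular}{|c|c|c|}
\hline
$\fg_\R$ & $b(\fg_\R)$ & Is $c(\fg_\R)=b(\fg_\R)$? \\
\hline
complex, $\mathfrak k$ & $\dim_\C\mathfrak k$ & yes \\
$\fsu^*(2n)$ & $n^2-1$ & yes \\
$\fso(n,1)$, $n\geq3$ & $3$ & yes \\
$\mathfrak f_{4(-20)}$ & $3$ & yes \\
$\mathfrak e_{6(-26)}$ & $8$ & yes \\
$\mathfrak e_{6(-14)}$ & $10$ & no \\
$\fso^*(2n)$, $n\geq5$ odd & $n(n-1)/2$ & no \\
$\fsu(p,q)$, $p>q$ & $2q^2+q$ & exactly when $p\geq5q-2$ \\
$\fsp(p,q)$, $p\geq q$ & $2q^2+q$ & yes \\
\hline
\end{tabular}
\end{table}

\begin{theorem}\label{Classificationthm}
The map $\Hit$ is flat if and only if every simple ideal of $\fg_\R$ is compact or has a positive answer in Table \ref{Formstbl}.
\end{theorem}

\begin{proof}
Both $b$ and $c$ are additive over simple ideals, both vanish for compact ideals, and $c\leq b$ by Lemma \ref{Regularlem}. By Theorem \ref{Criterionthm} and Proposition \ref{Multiplicityprp}, it remains to verify the last column of the table. The last two rows are Propositions \ref{SUprp} and \ref{Spprp}.

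\emph{Complex algebras.} Here $\fg=\mathfrak k\oplus\theta\mathfrak k$, and Lemma \ref{Doublelem} gives $c(\bt)\geq\dim\mathfrak k$.

\emph{$\fsu^*(2n)$.} Here $\fm$ consists of the traceless self-adjoint operators on a symplectic space $V$. Every $e$-cyclic subspace is isotropic. Splitting off dual pairs of irreducible submodules, we can write $V=V'\oplus V''$ with $V'$ and $V''$ Lagrangian and stable under the triple and $\nu$. The involution exchanges $\End(V')$ and $\End(V'')$, so their sum contributes at least $n^2$ by Lemma \ref{Doublelem}. The scalars account for $1$ of this, so $c(\bt)\geq n^2-1$.

\emph{$\fso(n,1)$ and $\mathfrak f_{4(-20)}$.} If $e\neq0$, the string spanned by the triple contributes $3$. If $e=0$, then $c(\bt)\geq\dim\fh^{\mu<0}+\dim\fm^{\mu\leq0}$. This is $\dim\fm\geq3$ when $\mu=0$. Otherwise the first term is at least $1$, since $\fh$ is semisimple, and the second is at least $2$.

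\emph{$\mathfrak e_{6(-26)}$.} Here $\fm$ is the $26$-dimensional representation of $F_4$, and the nilpotent orbits are the zero orbit, the orbit of highest weight vectors and the regular orbit \cite[Section 9.6]{CM}. In the first case $c(\bt)\geq\dim\fm^{\mu\leq0}\geq13$, and the last case is Lemma \ref{Regularlem}. In the second case $h$ is the coroot of a short root. The space $\fm^{h=-1}$ is $8$-dimensional and consists of bottoms of strings of length $2$. The element $\nu$ lies in the derived algebra $\fso_7$ of $\fh^{h=0}$, so its eigenvalues on this space are symmetric about $0$. Hence at least four of these strings contribute, and $c(\bt)\geq8$.

\emph{$\mathfrak e_{6(-14)}$ and $\fso^*(2n)$.} These are Hermitian. Let $\zeta$ be the central element of $\fh$ acting by $\pm1$ on the summands $\fm^\pm$ of $\fm$. Let $e\in\fm^+$ be a highest root vector of $\fg$, and take $\nu=3(h/2-\zeta)$. The only string of length $3$ is the triple itself, which contributes $3$. A string of length $2$ with top in $\fh$ has centre $3/2$ and contributes nothing, and the other strings of length $2$ appear in neither sum of (\ref{Stringeqn}). The strings of length $1$ in $\fh$, $\fm^+$ and $\fm^-$ have centres $0$, $-3$ and $3$. So
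\[
c(\bt)=3+\dim(\fm^+)^{h=0}.
\]
This is $3+5<10$ for $\mathfrak e_{6(-14)}$. For $\fso^*(2n)$ it is $3+\binom{n-2}{2}$, which is less than $\binom n2$ when $n\geq5$.
\end{proof}

\appendix
\section{The algebras $\fsu(p,q)$ and $\fsp(p,q)$}\label{Classicalscn}

In both cases $\fg$ acts on a space $V=V_+\oplus V_-$, with $\fh$ preserving the summands and $\fm$ exchanging them. A weighted triple decomposes $V$ into strings $V_a$, of length $l_a=2j_a+1$ and centre $u_a$, whose weight vectors have alternating signs. We put $\rho_a=\lfloor l_a/2\rfloor$ and $I_a=[u_a-j_a,u_a+j_a]$, and we place the bottom and top of $V_a$ at the two ends of $I_a$. A string of odd length is \emph{positive} or \emph{negative} according to the sign of its ends. A string of even length is called \emph{even}, and its \emph{orientation} is the sign of its top.

In this appendix we calculate contributions with the condition $u<j+1$ in (\ref{Stringeqn}) replaced by $u\leq j$. This gives a lower bound for $c(\bt)$, which is exact when $\ad\,\mu$ has integer eigenvalues. We write $C(a,b)$ for the contribution of $\Hom(V_b,V_a)\oplus\Hom(V_a,V_b)$.

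\begin{lemma}\label{Pairlem}
The module $\End(V_a)$ contributes $2\rho_a^2+\rho_a$. For two strings, the following hold.
\begin{itemize}
\item[(i)] If both are odd of the same sign, then $C(a,b)\geq(l_a-1)(l_b-1)$.
\item[(ii)] If both are odd of opposite signs, or both are even of the same orientation, then $C(a,b)\geq l_al_b$, and the inequality is strict if $u_a=u_b$.
\item[(iii)] If $l_a\equiv l_b \pmod 2$ and $I_a\cap I_b=\emptyset$, then $C(a,b)=l_al_b$.
\item[(iv)] If $V_a$ is odd of sign $\epsilon$ and $V_b$ is even, then $C(a,b)\geq l_al_b-\max(l_a-1,l_b)$. If some point of $I_a$ lies beyond the end of $V_b$ of sign $-\epsilon$, then $C(a,b)\geq(l_a-1)l_b$.
\item[(v)] Let $V_a$ have length $1$ and sign $\epsilon$. If $V_b$ is odd of sign $\epsilon$, then $C(a,b)$ is $0$ if $u_a\in I_b$ and $l_b$ otherwise. If $V_b$ is even, then $C(a,b)$ is $0$, $l_b$ or $2l_b$ according to whether $u_a$ lies beyond the end of sign $-\epsilon$, in $I_b$, or beyond the end of sign $\epsilon$.
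\end{itemize}
\end{lemma}

\begin{proof}
The strings in $\End(V_a)$ have centre $0$ and tops $e^j$ for $0\leq j<l_a$. Those with $j$ odd contribute $2j+1$, which gives the first statement.

The module $\Hom(V_b,V_a)$ consists of strings with centre $u=u_a-u_b$ and lengths $\ell_i=l_a+l_b-1-2i$, for $0\leq i<\min(l_a,l_b)$. Let $\eta$ be the product of the signs of the top of $V_a$ and the bottom of $V_b$. The top of the $i$-th string lies in $\fh$ exactly when $\eta(-1)^i=1$.

Consider a string of length $\ell=2j+1$ together with its dual. If $\ell$ is odd, they contribute $\ell$ when $|u|>j$. When $|u|\leq j$, they contribute $0$ or $2\ell$ according to whether the top is in $\fh$ or $\fm$. If $\ell$ is even, they contribute $\ell$ when $|u|\leq j$. When $|u|>j$, they contribute $\ell(1-\mathrm{sgn}\,u)$ or $\ell(1+\mathrm{sgn}\,u)$ according to whether the top is in $\fh$ or $\fm$.

Put $A=\sum(-1)^i\ell_i$, summed over the $i$ with $\ell_i\geq2|u|+1$. Then $0\leq A\leq l_a+l_b-1$, and $A=0$ exactly when $I_a\cap I_b=\emptyset$. If $l_a\equiv l_b$, we obtain
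\[
C(a,b)=l_al_b-\eta A,
\]
which gives (i)--(iii) and the first half of (v).

If $l_a$ is odd and $l_b$ is even, the full alternating sum of the $\ell_i$ is $l_b$, so
\[
C(a,b)=l_al_b-\eta\,\mathrm{sgn}(u)(l_b-A).
\]
Here $\eta\,\mathrm{sgn}(u)=1$ exactly when the end of $V_b$ of sign $-\epsilon$ points towards $u_a$. This gives the rest of (v) and the first bound in (iv). The second bound is immediate unless that end points away from $u_a$. In that case the hypothesis gives $|u|+j_b<j_a$, so that $A=l_b$.
\end{proof}

\begin{proposition}\label{SUprp}
For $\fg_\R=\fsu(p,q)$ with $p\geq q\geq1$, we have $c(\fg_\R)=2q^2+q$ if and only if $p\geq5q-2$.
\end{proposition}

\begin{proof}
The scalars contribute nothing, so we may work in $\End(V)$, with $\dim V_-=q$.

First take $q-1$ strings of length $2$ with negative top, on disjoint intervals with integer ends. Add $p-q+1$ positive strings of length $1$ at a common integer above all of them, and one negative string of length $1$ at an integer below all of them. By Lemma \ref{Pairlem},
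\[
c(\bt)=3(q-1)+4\binom{q-1}{2}+(p-q+1)=2q^2+q+(p-5q+2).
\]
So the condition is necessary.

Now assume that $p\geq5q-2$, and let $\bt$ be arbitrary. Suppose that $V$ has $n_1$ positive strings of length $1$, and let $a,b$ run over the other strings. Let $n_+$ and $n_-$ be the numbers of these which are positive and negative. Let $q_a\geq1$ be the number of negative vectors in $V_a$, so that $\sum q_a=q$. Counting signs gives
\begin{equation}\label{Singleseqn}
n_1=p-q+n_--n_+\geq4q-2+n_--n_+>0.
\end{equation}
Among the positive strings of length $1$, choose one, $V_0$, which minimises $\sum_aC(0,a)$, and put $\varphi_a=C(0,a)$. Then
\begin{equation}\label{SUboundeqn}
c(\bt)\geq n_1\sum_a\varphi_a+\sum_a(2\rho_a^2+\rho_a)+\sum_{a<b}C(a,b).
\end{equation}
By (ii) and (v), either $\varphi_a=0$ or $\varphi_a\geq l_a$, and the second case always holds if $V_a$ is negative.

Put $w_a=4q_a-1$ if $V_a$ is positive and $w_a=4q_a$ otherwise. Put $w_a'=4q_a-1$ if $V_a$ is negative and $w_a'=0$ otherwise. By (\ref{Singleseqn}), $w_a'+\sum_{b\neq a}w_b\leq n_1$ for every $a$. So by (\ref{SUboundeqn}), it suffices to show that
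\[
2\rho_a^2+\rho_a+\varphi_aw_a'\geq2q_a^2+q_a,\qquad C(a,b)+\varphi_aw_b+\varphi_bw_a\geq4q_aq_b.
\]
The first inequality holds because $\rho_a=q_a$ unless $V_a$ is negative, in which case $\rho_a=q_a-1$ and $\varphi_a\geq1$.

For the second, suppose first that $V_a$ is negative, so that $\varphi_a\geq q_a$. Then $\varphi_aw_b\geq4q_aq_b$ unless $V_b$ is positive, and in that case the missing term $q_a$ is supplied by (ii). Next, if $V_a$ is not negative and $\varphi_a\neq0$, then $\varphi_aw_b\geq2q_a\cdot3q_b$.

By symmetry, we are left with the case $\varphi_a=\varphi_b=0$. By (v), $u_0$ then lies in the interval of whichever of the two strings is positive, and beyond the negative end of whichever is even. If both are positive we apply (i), and if one is positive and one is even we apply (iv). If both are even, then either they lie on the same side of $u_0$ and have the same orientation, or their intervals are disjoint, and we apply (ii) or (iii). In each case $C(a,b)\geq4q_aq_b$.
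\end{proof}

\begin{proposition}\label{Spprp}
For $\fg_\R=\fsp(p,q)$ with $p\geq q\geq1$, we have $c(\fg_\R)=2q^2+q$.
\end{proposition}

\begin{proof}
Here $V_+$ and $V_-$ are orthogonal symplectic spaces of dimensions $2p$ and $2q$. Every string is isotropic: an odd string carries no invariant skew form, and the ends of an even string are orthogonal. Splitting off dual pairs, we can write $V=V'\oplus(V')^*$, where $V'=\bigoplus V_a$ has $p$ positive and $q$ negative vectors. Then
\[
\fg=\End(V')\oplus S^2V'\oplus S^2(V')^*.
\]
The dual string $V_{a^*}$ is the mirror image of $V_a$ in the origin. So an odd string and its dual have the same sign, while an even string and its dual have opposite orientations.

A pair $a\neq b$ contributes $D(a,b)=C(a,b)+C(a,b^*)=C(a,b)+C(a^*,b)$. A single string contributes at least $2\rho_a^2+\rho_a$. It contributes at least $1$ more if it is odd and $u_a\neq0$, since $S^2V_a$ then contains a string of length $1$ in $\fh$ with centre $2u_a$.

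Put $X(a,b)=D(a,b)-4\rho_a\rho_b$. By (i), (ii) and (iv) of Lemma \ref{Pairlem}, we always have $X(a,b)\geq0$, and moreover:
\begin{itemize}
\item[(a)] if $V_a$ is positive and $V_b$ is negative, then $X(a,b)\geq4\rho_a+4\rho_b+2$, with strict inequality if $u_a=u_b=0$;
\item[(b)] if $V_a$ is odd with $\rho_a\geq1$ and $V_b$ is even, then $X(a,b)\geq4\rho_b$.
\end{itemize}

We claim that if $V_a$ is positive, $V_{a'}$ is negative and $V_b$ is even, then
\begin{equation}\label{Tripleeqn}
X(a,b)+X(a',b)\geq4\rho_b.
\end{equation}
By (b), we may assume that $V_a$ and $V_{a'}$ have length $1$. If both terms are non-zero, each is at least $l_b=2\rho_b$ by (v). If $X(a,b)=0$, then both of $\pm u_a$ lie beyond the negative end of $V_b$, and hence so does $0$. So one of $\pm u_{a'}$ lies beyond that end, and $X(a',b)\geq2l_b$ by (v). The case $X(a',b)=0$ is symmetric.

Let $V'$ have $n_+$ positive and $n_-$ negative strings, and put $R=\sum\rho_a$. Then $q=R+n_-$ and $n_+\geq n_-$. Match the negative strings with distinct positive strings. Each matched pair gains $1$, either from the strict case of (a) or from a string with non-zero centre. Summing (a) over all pairs of opposite sign, and (\ref{Tripleeqn}) over the matched pairs and the even strings, gives
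\[
c(\bt)\geq2R^2+R+4n_-R+2n_+n_-+n_-\geq2q^2+q.
\]
The reverse inequality for $c(\fg_\R)$ is Lemma \ref{Regularlem}.
\end{proof}

\end{document}
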